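\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{{\mathsf T}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\Id}{\mathrm{Id}}
\title{Finding Weighted Minimum Cuts in Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a global minimum cut of an undirected graph, with edge
weights given in binary, can be found deterministically in logarithmic
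space. Deciding edge connectivity is therefore complete for
$\mathsf L$. The problem was placed in $\mathsf{NC}$ by Karger and
Motwani in the 1990s, and to our knowledge it was not known to lie even
in $\mathsf{NL}$. More generally, on an $n$-vertex input of length $N$
we list all $\alpha$-approximate minimum $k$-cuts in space
$O(\alpha k\log n+\log N)$.

The algorithm uses a sample that, like a weak skeleton, must be light
at the desired cut and needs only lower bounds elsewhere. We prove such
lower bounds for exponentially many cuts using $O(\log n)$ random bits.
The main tool is a hitting property of expander walks for subspaces. It
also gives the lower-bound half of Karger's sampling theorem for the
minimum-cut value with a logarithmic seed.
\end{abstract}

\section{Introduction}

This paper concerns the memory needed to find a global minimum cut. The
input is an undirected graph $G=(V,w)$ on $n\geq2$ vertices, with
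nonnegative integer weights written in binary, and $N$ is the input
length. The value $c_G(S)$ of a shore $\varnothing\ne S\subsetneq V$ is
the weight of the edges leaving $S$, and $\lambda(G)$ is the least such
value. The input is read-only, the output is write-only, and we count
the bits of working memory.

Two neighboring problems are well understood. Deciding whether
$\lambda(G)>0$ is undirected connectivity, which is in $\mathsf L$ by
Reingold's theorem~\cite{Rei08}. Trying all small sets of edges extends
this to the test $\lambda(G)\geq b$ in space $O(b\log N)$, which is
logarithmic only for constant $b$. At the other extreme, minimum
$s$--$t$ cut with binary capacities is $\mathsf P$-complete~\cite{GSS82}.

Global minimum cut has remained between the two. Karger's contraction
algorithm placed it in $\mathsf{RNC}$~\cite{Kar93}. Karger and
Motwani~\cite{KM97} then placed it in $\mathsf{NC}$, and hence in
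polylogarithmic space. We know of no earlier deterministic algorithm
using space $o(\log^2N)$, even for simple unweighted graphs. Random
contraction can be simulated in logarithmic space, but the simulation
rereads polynomially many random bits. A derandomization of
$\mathsf{BPL}$, where each random bit is read once, does not apply to it.

We show that minimum cut is in $\mathsf L$. In the same space we can
list all minimum cuts, and all cuts within any fixed factor of the
minimum, provided that $\lambda(G)>0$. The result extends to minimum
$k$-cut for fixed $k$ and to hypergraphs of bounded rank.

A related idea appears in the recent deterministic cut-query algorithm of
Lee~\cite{Lee26}. Karger's near-linear time algorithm~\cite{Kar00}
begins with a random sample that approximates every cut. Lee replaces
this sample by a \emph{weak skeleton}, in which all cuts are bounded from
below and only minimum cuts are bounded from above. He builds it from
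two graphs. One is accurate on a restricted family of cuts, and the
other is a light protection graph that keeps the remaining cuts large.
A skeleton with the same asymmetry underlies Li's deterministic
almost-linear time algorithm~\cite{Li21}.

This asymmetry suits small space. We can afford pairwise independent
samples. They have poor upper tails, but they give useful lower bounds
after truncation. The protection graphs of~\cite{Lee26,Li21} come from
hierarchical decompositions, which we do not know how to compute in
logarithmic space. We show that $O(\log n)$ pairwise independent
samples, with seeds taken along an expander walk, already provide the
protection. The proof uses a reweighting of $G$ that the algorithm never
computes.

Section~\ref{sec:roadmap} gives a roadmap of the algorithm.
Section~\ref{sec:sampling-overview} explains the sampling theorem behind
it, and Section~\ref{sec:skeleton-overview} explains how that theorem
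gives a weak skeleton with a factor close to one. The proofs are in
Sections~\ref{sec:prelim}--\ref{sec:skeleton}.

\paragraph{Sources of the ingredients.}
Combining pairwise independence with an expander walk is due to Karger
and Motwani~\cite{KM97}, whose work is the closest to ours. They use it
to isolate a minimum cut from polynomially many near-minimum cuts, and
they rely on a separate $\mathsf{NC}$ approximation algorithm to exclude
the larger cuts. Our contribution is an analysis covering all cuts,
which removes that algorithm.

The reweighting is the maximum-entropy construction for spanning
trees~\cite{AGMOS17}, a case of the scaling of Barthe and
Forster~\cite{Bar98,For02}. Bounded-independence edge sampling was
studied by Alon and Nussboim~\cite{AN08}, and was used for small-space
spectral sparsification by Doron, Murtagh, Vadhan, and
Zuckerman~\cite{DMVZ20}. Putterman, Vadhan, and Zaripov~\cite{PVZ26}
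also analyze sampling through a reweighting with small leverage scores.
They preserve connectivity at rate $1/2$ with seed length
$O(\log m\log\log m)$ on $m$ edges. Our subspace lemma is a matrix form
of the hitting bound of Ajtai, Koml\'os, and Szemer\'edi~\cite{AKS87}.
Its proof uses the tensor-product device from the matrix expander
Chernoff bound~\cite{GLSS18} and the decomposition of an expander due to
Rozenman and Vadhan~\cite{RV05}.

\section{The logspace algorithm: a roadmap}\label{sec:roadmap}

A \emph{$k$-cut} is a partition $\cS$ of $V$ into $k$ nonempty blocks.
Its weight $w(\cS)$ is the total weight of the edges joining different
blocks, and $\lambda_k$ is the minimum weight of a $k$-cut. Thus
$\lambda_2=\lambda(G)$.

To find a cut, we use an edge set resembling an extreme case of a weak
skeleton. The desired cut should have value zero, and all but a bounded
number of other cuts should have positive value.

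\begin{definition}[Skeleton for a cut]\label{def:skeleton}
An edge set $K$ is a \emph{$q$-skeleton} for a partition $\cS$ if no edge
of $K$ joins different blocks of $\cS$ and the graph $(V,K)$ has at most
$q$ components.
\end{definition}

Given such a $K$, the $k$-cut $\cS$ is described by assigning one of $k$
labels to each component. It therefore suffices to give some skeleton a
short description from which its edges can be recomputed.

\paragraph{The pipeline.}
For $k=2$, the algorithm tries every combination of the following
choices.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item \emph{Sample.} Choose a power of two close to $\lambda(G)$ and a
walk of length $O(\log n)$ on a constant-degree expander. Each vertex of
the walk is the seed of a sparse edge sample, called a \emph{layer}.
\item \emph{Select.} Choose a subset of the layers and let $K$ be their
union. The intended subset consists of the layers that avoid the desired
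cut.
\item \emph{Label.} If $K$ has few components, label them and evaluate
the resulting cut in $G$.
\end{enumerate}
The choices take $O(\log N)$ bits altogether, and Reingold's algorithm
finds the components. For general parameters we obtain the following.

\begin{theorem}[Light cuts in small space]\label{thm:main}
There is a deterministic algorithm that, given $G$ and integers
$2\leq k\leq n$ and $\alpha\geq1$, uses space
\[
 O(\alpha k\log n+\log N)
\]
and outputs $\lambda_k$. If $\lambda_k>0$, it also lists, once each, all
$k$-cuts of weight at most $\alpha\lambda_k$. If $\lambda_k=0$, it
outputs the components of the positive-weight edges. The $k$-cuts of
weight zero are then the groupings of these components into $k$ blocks.
\end{theorem}

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item A minimum cut can be found in space $O(\log N)$. Given $G$ and
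$b$, deciding whether $\lambda(G)\geq b$ is $\mathsf L$-complete under
$\mathsf{NC}^1$ reductions.
\item A minimum $k$-cut of a weighted hypergraph whose hyperedges have at
most $r\geq2$ vertices can be found in space $O(rk\log n+\log N)$.
\end{enumerate}
\end{corollary}

\section{Connectivity along an expander walk}\label{sec:sampling-overview}

A layer at \emph{scale} $W$ contains each edge $e$ with probability about
$\min\{1,w_e/W\}$, pairwise independently. Section~\ref{sec:prelim}
gives the exact definition. Let $D$ be the set of edges of the desired
cut. If $w(D)\leq W/4$, most layers avoid $D$. We must show that those
layers connect the well-connected pieces of $G-D$.

Call a vertex set $U$ \emph{$\sigma$-strong} in a weighted graph if, for
every partition of $U$ into $j$ nonempty blocks, the edges inside $U$
that join different blocks have total weight at least $\sigma(j-1)$.

\begin{theorem}[Sampling theorem]\label{thm:sampling}
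Let $0<\sigma\leq W$, let $D$ be an edge set with $w(D)\leq W/4$, and let
$\cP$ be a partition of $V$ into sets that are $\sigma$-strong in $G-D$.
Let $K_1,\ldots,K_t$ be the layers at scale $W$ along a random walk. Fix
a nonempty $I\subseteq\{1,\ldots,t\}$ and put
\[
 K=\bigcup\{K_i:\ i\in I,\ K_i\cap D=\varnothing\}.
\]
Then every block of $\cP$ lies in a single component of $(V,K)$, except
with probability at most
\[
 n\exp\Bigl(-\frac{\sigma}{32W}\,(|I|-1)\Bigr).
\]
\end{theorem}

For independent layers, one could argue that each new layer merges a
fraction of the current components. On a walk this argument breaks down,
because the set of useful seeds depends on the earlier seeds. A union
bound over cuts also fails. There are exponentially many cuts, while
each nonempty event on $O(\log n)$ bits has probability $n^{-O(1)}$. We
use a measure of progress that is fixed before the walk begins.

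\paragraph{Ingredient 1: a certificate of connectivity.}
We assign a unit vector $u_e\in\R^d$ to each edge inside a block. A set
of these edges connects every block exactly when its vectors span
$\R^d$. Strength lets us choose the vectors so that
\[
 \sum_e\ell_e\,u_eu_e^\T=\Id
 \qquad\text{with}\qquad \ell_e\leq 2w_e/\sigma .
\]
This one identity replaces the separate lower bounds for individual
cuts. It is chosen with full knowledge of $G$ and $D$.

\paragraph{Ingredient 2: one layer covers every direction on average.}
Let $P$ be the orthogonal projection onto the span of a layer, and set
$P=0$ if the layer meets $D$. A second-moment calculation gives
$\E P\succeq\frac{\sigma}{16W}\Id$. Passing to a projection is the
truncation mentioned in the introduction. It discards any excess weight
that a layer puts in one direction, which is harmless for a lower bound.

\paragraph{Ingredient 3: the walk covers all directions at once.}
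A vector orthogonal to all the chosen subspaces is fixed by the product
of the matrices $\Id-P$ along the walk. We show that the expected squared
Frobenius norm of this product decays geometrically from an initial value
of at most $d$. The cost of handling every cut is thus a factor of
$d<n$.

\section{A weak skeleton from a short seed}\label{sec:skeleton-overview}

Karger's sampling theorem~\cite{Kar99} reduces the minimum-cut value to
$O(\log n)$ while preserving cuts up to a factor close to one. The
following one-sided version needs only a logarithmic seed. It is not
used in the proof of Theorem~\ref{thm:main}.

\begin{theorem}[Weak skeletons]\label{thm:weak}
Fix $\varepsilon=1/b$ for an integer $b\geq10$. Given $G$, an integer
$0<\Lambda\leq\lambda(G)$, and $O_\varepsilon(\log n)$ uniform random
bits, one can compute in space $O_\varepsilon(\log N)$ an unweighted
multigraph $H$, made of copies of edges of $G$, with the following
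properties. For a number $\kappa=\Theta_\varepsilon(\log n)$,
\[
 \Pr[\lambda(H)\geq\kappa]\geq1-\frac{\varepsilon}{n},
 \qquad
 \E\,c_H(S)\leq(1+6\varepsilon)\,\kappa\,\frac{c_G(S)}{\Lambda}
 \quad\text{for every shore }S.
\]
If $\Lambda=\lambda(G)$, each fixed minimum cut of $G$ is a
$(1+28\varepsilon)$-approximate minimum cut of $H$ with probability
greater than $1/2$.
\end{theorem}

The last guarantee is for one minimum cut at a time, whereas Lee's
definition asks for all of them at once. The construction follows his
two-part form, $H=F+J$. The protection graph $J$ consists of an
$\varepsilon$ fraction as many layers as $F$, so it adds little to a
minimum cut. Theorem~\ref{thm:sampling} shows that $J$ nevertheless has
connectivity $\Omega_\varepsilon(\kappa)$. Hence only polynomially many
cuts have value below $\kappa$ in $J$. The graph $F$ needs to be accurate
on these cuts alone, and for them a union bound is affordable.

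\section{Preliminaries and logspace primitives}\label{sec:prelim}

We assume $n\leq N$. Parallel edges of $G$ are merged, and loops and
edges of weight zero are ignored. Each edge $e$ has a distinct identifier
$\iota(e)\in\{0,\ldots,n^2-1\}$ determined by its endpoints. For
symmetric matrices, $A\preceq B$ means that $B-A$ is positive
semidefinite. We write $\|A\|$ for the operator norm and $\|A\|_F$ for
the Frobenius norm.

Iterated addition, multiplication of two integers, and comparison are
computable in logarithmic space. A constant number of space-bounded
procedures can be composed by recomputing intermediate output bits on
demand. By Reingold's theorem~\cite{Rei08}, one can decide in space
$O(\log n)$ whether two vertices of an undirected $n$-vertex graph are
connected.

\paragraph{Layers.}
Fix a prime $Q\geq4n^2$ and a positive integer scale $W$. The set of
seeds is $\Omega=\mathbb Z_Q^2$. The layer of a seed $s=(a,a')$ is
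\[
 K(s)=\bigl\{e:\ W\cdot\bigl((a\,\iota(e)+a')\bmod Q\bigr)<Q\,w_e\bigr\}.
\]
For a uniform seed, the residues of two distinct edges are independent
and uniform. The events $e\in K(s)$ are therefore pairwise independent,
and their probabilities $p_e$ satisfy
\begin{equation}\label{eq:marginals}
 \min\{1,w_e/W\}\leq p_e\leq w_e/W+1/Q .
\end{equation}

\paragraph{Walks.}
The Margulis--Gabber--Galil graph on $\mathbb Z_Q^2$ is undirected and
$8$-regular, and its neighbors are given by affine maps. All its
nontrivial adjacency eigenvalues have absolute value at most $5\sqrt2$
\cite{GG81}; see~\cite[Theorem~8.2]{HLW06}. We use its sixth power. Its
transition matrix $A$ is symmetric and satisfies
\begin{equation}\label{eq:expander}
 \|A-\Pi\|\leq(5\sqrt2/8)^6<1/2,
\end{equation}
where $\Pi$ is the orthogonal projection onto the constant vectors in
$\R^\Omega$. A \emph{random walk} $s_1,\ldots,s_t$ starts at a uniform
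seed and follows $A$. Its layers are $K_i=K(s_i)$. A walk is described
by $O(\log Q+t)$ bits. From this description, membership in any $K_i$ is
decidable in space $O(\log Q+\log t+\log N)$ whenever $W$ has $N^{O(1)}$
bits, each computable in that space.

\section{Proof of the sampling theorem}\label{sec:sampling}

Fix $D,\sigma,\cP$ as in Theorem~\ref{thm:sampling}. Let $E'$ be the set
of edges of $G-D$ with both endpoints in one block, and put $d=n-|\cP|$.
If $d=0$ there is nothing to prove, so assume $d\geq1$. Since $\sigma>0$,
the components of $(V,E')$ are exactly the blocks of $\cP$.

\subsection{A certificate of connectivity}

\begin{lemma}[Reweighting]\label{lem:reweight}
There are unit vectors $u_e\in\R^d$ and numbers
$0<\ell_e\leq\min\{1,2w_e/\sigma\}$, for $e\in E'$, such that
\begin{equation}\label{eq:isotropic}
 \sum_{e\in E'}\ell_e\,u_eu_e^\T=\Id .
\end{equation}
Moreover, a subset of $E'$ connects every block of $\cP$ if and only if
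its vectors span $\R^d$.
\end{lemma}

\begin{proof}
Orient the edges arbitrarily and choose one root in each block. Let
$b_e\in\R^d$ be the signed incidence vector of $e$ with the root
coordinates deleted. Each $b_e$ is nonzero, and a subset of $E'$ connects
every block exactly when its vectors $b_e$ span $\R^d$. For
$y\in\R_{\geq0}^{E'}$ define
\[
 L(y)=\sum_{e\in E'}\exp(-y_e)\,b_eb_e^\T,\qquad
 \Phi(y)=\ln\det L(y)+\frac2\sigma\sum_{e\in E'}w_ey_e .
\]
The matrix $L(y)$ is positive definite, so $\Phi$ is smooth.

We first show that $\Phi$ attains a minimum. Let $T$ consist of a minimum
spanning tree of each block under the lengths $y$. For $x\geq0$, let
$q(x)$ be the number of components formed by the edges of $E'$ of length
at most $x$. By Kruskal's algorithm, $T$ has exactly $q(x)-|\cP|$ edges
longer than $x$. Every edge of $E'$ between two of these components is
longer than $x$. Applying strength in each block gives
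\[
 \sigma\,(q(x)-|\cP|)\leq\sum_{e\in E':\,y_e>x}w_e .
\]
Integrating over $x$ yields
$\sum_{e\in T}y_e\leq\sigma^{-1}\sum_ew_ey_e$. By the matrix-tree theorem,
$\det L(y)$ is a sum of positive terms, one of which is
$\exp(-\sum_{e\in T}y_e)$. Hence
\[
 \Phi(y)\geq\frac1\sigma\sum_{e\in E'}w_ey_e .
\]
All $w_e$ are positive, so $\Phi$ tends to infinity with $\|y\|$ and has
a minimizer $y$ on the nonnegative orthant.

Put $L=L(y)$ and $\ell_e=\exp(-y_e)\,b_e^\T L^{-1}b_e>0$. Increasing any
coordinate of $y$ is feasible, so
\[
 0\leq\frac{\partial\Phi}{\partial y_e}=-\ell_e+\frac{2w_e}{\sigma}.
\]
Let $u_e$ be $L^{-1/2}b_e$ scaled to unit length. Then
$\sum_e\ell_eu_eu_e^\T=L^{-1/2}LL^{-1/2}=\Id$, which also forces
$\ell_e\leq1$. An invertible linear map and nonzero scalings do not
change which subsets span.
\end{proof}

\subsection{The projection of one layer}

For a seed $s$ with $K(s)\cap D=\varnothing$, let $P_s$ be the orthogonal
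projection onto the span of $\{u_e:e\in K(s)\cap E'\}$. For every other
seed let $P_s=0$.

\begin{lemma}[One layer]\label{lem:layer}
For a uniform seed $s$, we have $\E P_s\succeq\dfrac{\sigma}{16W}\,\Id$.
\end{lemma}

\begin{proof}
Put $\theta=\sigma/(2W)\leq1$. By \eqref{eq:marginals} and
Lemma~\ref{lem:reweight},
\[
 \theta\ell_e\leq\min\{\theta,w_e/W\}\leq p_e\qquad(e\in E').
\]
Thus $a_e=\theta\ell_e/p_e$ lies in $(0,1]$. Consider the positive
semidefinite random matrix
\[
 X=\sum_{e\in K(s)\cap E'}a_e\,u_eu_e^\T .
\]
Its range is the span of the sampled vectors, and \eqref{eq:isotropic}
gives $\E X=\theta\,\Id$. Using pairwise independence and
$(u_eu_e^\T)^2=u_eu_e^\T$, we get
\begin{equation}\label{eq:second}
 \E X^2=(\E X)^2+\sum_{e\in E'}p_e(1-p_e)\,a_e^2\,u_eu_e^\T
 \preceq(\theta^2+\theta)\,\Id\preceq2\theta\,\Id .
\end{equation}

Let $\chi$ be the indicator of the event $K(s)\cap D=\varnothing$. By
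\eqref{eq:marginals}, $\sum_{f\in D}p_f\leq1/4+n^2/Q\leq1/2$. An edge
$e\in E'$ is not in $D$, so pairwise independence gives
\[
 \Pr[e\in K(s),\ \chi=1]\geq p_e-\sum_{f\in D}p_ep_f\geq p_e/2 .
\]
Consequently
\begin{equation}\label{eq:first}
 \E[\chi X]\succeq\frac\theta2\,\Id .
\end{equation}

The function $x/2-x^2/16=1-(1-x/4)^2$ vanishes at zero and never exceeds
one. Applying it to the eigenvalues of $X$ shows that $X/2-X^2/16$ is at
most the projection onto the range of $X$. Therefore
\[
 P_s\succeq\chi\Bigl(\frac X2-\frac{X^2}{16}\Bigr)
 \succeq\frac{\chi X}{2}-\frac{X^2}{16}.
\]
By \eqref{eq:second} and \eqref{eq:first}, the expectation of the right
side is at least $(\theta/4-\theta/8)\,\Id=\frac{\sigma}{16W}\Id$.
\end{proof}

\subsection{Subspaces along a walk}

\begin{lemma}[Subspace hitting]\label{lem:walk}
Let $(P_s)_{s\in\Omega}$ be orthogonal projections on $\R^d$ with
$\E_sP_s\succeq\mu\,\Id$. Let $s_1,\ldots,s_t$ be a random walk, and fix
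a nonempty $I\subseteq\{1,\ldots,t\}$. The probability that the ranges of
the $P_{s_i}$, $i\in I$, fail to span $\R^d$ is at most
$d\,(1-\mu/2)^{|I|-1}$.
\end{lemma}

\begin{proof}
Write $I=\{i_1<\cdots<i_r\}$. The claim is trivial for $r=1$, so let
$r\geq2$. Put $R_s=\Id-P_s$ and $M=R_{s_{i_r}}\cdots R_{s_{i_1}}$. If the
ranges fail to span, some unit vector is orthogonal to all of them. That
vector is fixed by $M$, so $\|M\|_F^2\geq1$. By Markov's inequality it
suffices to bound $\E\|M\|_F^2$.

Let $\omega=\sum_{j=1}^d\mathbf e_j\otimes\mathbf e_j$, where the
$\mathbf e_j$ are the standard basis vectors. Then $\|\omega\|^2=d$ and
$\|M\|_F^2=\omega^\T(M\otimes M)\,\omega$. On the space
$\R^\Omega\otimes\R^{d^2}$, let $\mathbf R$ be the block-diagonal matrix
whose block at $s$ is $R_s\otimes R_s$. It is an orthogonal projection.
Put
\[
 \mathbf A_j=A^{\,i_{j+1}-i_j}\otimes\Id,\qquad
 \mathbf\Pi=\Pi\otimes\Id,\qquad
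 z=|\Omega|^{-1/2}\,\mathbf 1\otimes\omega .
\]
The seed $s_{i_1}$ is uniform. Summing over the values of
$s_{i_1},\ldots,s_{i_r}$, and then using $\mathbf R^2=\mathbf R$ and
$\|z\|^2=d$, gives
\begin{equation}\label{eq:product}
 \E\|M\|_F^2
 =z^\T\mathbf R\mathbf A_{r-1}\mathbf R\cdots\mathbf R\mathbf A_1\mathbf R\,z
 \leq d\prod_{j=1}^{r-1}\|\mathbf R\mathbf A_j\mathbf R\| .
\end{equation}

Write $\mathbf A_j=\frac12\mathbf\Pi+\frac12\mathbf C_j$, where
$\mathbf C_j=\mathbf\Pi+2(\mathbf A_j-\mathbf\Pi)$. The two summands of
$\mathbf C_j$ act on orthogonal subspaces, and
$\|\mathbf A_j-\mathbf\Pi\|\leq1/2$ by \eqref{eq:expander}. Hence
$\|\mathbf C_j\|\leq1$. Since $\mathbf R$ and $\mathbf\Pi$ are orthogonal
projections,
\[
 \|\mathbf R\mathbf\Pi\mathbf R\|=\|\mathbf\Pi\mathbf R\|^2
 =\|\mathbf\Pi\mathbf R\mathbf\Pi\|=\|\E_s[R_s\otimes R_s]\| .
\]
Now $0\preceq R_s\otimes R_s\preceq R_s\otimes\Id$ and
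$\E_sR_s\preceq(1-\mu)\,\Id$, so the last norm is at most $1-\mu$. Each
factor in \eqref{eq:product} is therefore at most
$\frac12(1-\mu)+\frac12=1-\mu/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sampling}]
The projections of Lemma~\ref{lem:layer} are defined for all seeds before
the walk is chosen. Apply Lemma~\ref{lem:walk} with $\mu=\sigma/(16W)$.
Except with probability at most $n\exp(-\sigma(|I|-1)/(32W))$, the ranges
of the $P_{s_i}$, $i\in I$, span $\R^d$. Only layers avoiding $D$
contribute to these ranges. Thus the vectors of $K\cap E'$ span $\R^d$,
and $K$ connects every block by Lemma~\ref{lem:reweight}.
\end{proof}

\section{Listing the light cuts}\label{sec:algorithm}

\subsection{Deleting a light cut leaves few strong sets}

\begin{lemma}[Few strong sets]\label{lem:few}
Suppose $0<\sigma\leq\lambda_k/(4k)$. Let $\cS$ be a $k$-cut of weight at
most $\alpha\lambda_k$, and let $D$ be its set of crossing edges. Then
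$V$ has a partition into at most $4\alpha k$ sets that are
$\sigma$-strong in $G-D$.
\end{lemma}

\begin{proof}
For a partition $\cP$ of $V$, let $w'(\cP)$ be its weight in $G-D$.
Choose $\cP$ minimizing $w'(\cP)-\sigma|\cP|$, and put $q=|\cP|$.
Splitting a block into $j$ parts cannot lower this objective, so every
block is $\sigma$-strong in $G-D$. In particular each block is connected
in $G-D$. Hence $\cP$ refines $\cS$, and $q\geq k$.

Comparison with the one-block partition gives $w'(\cP)\leq\sigma(q-1)$.
Therefore
\[
 \sum_{U\in\cP}c_G(U)=2w(\cP)\leq2(\alpha\lambda_k+\sigma q).
\]
Take the $k-1$ blocks with the smallest values $c_G(U)$, and merge all
the others into one block. This is a $k$-cut, so
\[
 \lambda_k\leq\frac{k-1}{q}\cdot2(\alpha\lambda_k+\sigma q)
 \leq\frac{2\alpha k\lambda_k}{q}+\frac{\lambda_k}{2}.
\]
As $\lambda_k>0$, it follows that $q\leq4\alpha k$.
\end{proof}

From now on in this section, $Q$ is the least prime at least $4n^2$, and
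\[
 t=1024\,\alpha k\lceil\log_2n\rceil+1 .
\]

\begin{lemma}[A skeleton with a short description]\label{lem:exists}
Suppose $\lambda_k>0$, and let $\Lambda$ be the power of two with
$\lambda_k\leq\Lambda<2\lambda_k$. For every $k$-cut $\cS$ of weight at
most $\alpha\lambda_k$, there is a walk $s_1,\ldots,s_t$ such that the
union of some of its layers at scale $W=4\alpha\Lambda$ is a
$4\alpha k$-skeleton for $\cS$.
\end{lemma}

\begin{proof}
Let $D$ be the crossing edges of $\cS$, so that $w(D)\leq W/4$. Put
$\sigma=\Lambda/(8k)<\lambda_k/(4k)$ and take the partition $\cP$ of
Lemma~\ref{lem:few}. Then $\sigma/(32W)=1/(1024\alpha k)$. With
$I=\{1,\ldots,t\}$, the failure probability in
Theorem~\ref{thm:sampling} is at most
$n\exp(-\lceil\log_2n\rceil)<1$. So for some walk, the union of the
layers avoiding $D$ has at most $|\cP|\leq4\alpha k$ components. This
union contains no edge of $D$.
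\end{proof}

\subsection{The complete algorithm and its space bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a vertex a \emph{leader} of a graph on $V$ if it is the least vertex
of its component. Using Reingold's algorithm and a few counters, we can
count the leaders and find the rank of any vertex's leader among them.

First apply this to the positive-weight edges of $G$. We have
$\lambda_k=0$ exactly when there are at least $k$ components. In that
case output zero and the components. Otherwise find $Q\leq8n^2$ by trial
division.

A \emph{description} consists of
\begin{enumerate}[label=(\arabic*)]
\item an integer $j$ between zero and the bit length of $\sum_ew_e$;
\item a walk $s_1,\ldots,s_t$, given by its start and its edge labels;
\item a subset $B\subseteq\{1,\ldots,t\}$;
\item a function $g:\{1,\ldots,4\alpha k\}\to\{1,\ldots,k\}$.
\end{enumerate}
Since $k\leq n$, a description has $O(\alpha k\log n+\log N)$ bits. It
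defines the edge set $K=\bigcup_{i\in B}K(s_i)$ at scale
$W=4\alpha\cdot2^j$. If $(V,K)$ has at most $4\alpha k$ components, give
the label $g(i)$ to the component with the $i$th leader. Call the
description \emph{valid} if this bound holds and all $k$ labels occur. A
valid description defines a $k$-cut of $G$.

By Lemma~\ref{lem:exists}, every $k$-cut of weight at most
$\alpha\lambda_k$ has a valid description. Indeed, each component of its
skeleton lies within one of its blocks, so a suitable $g$ recovers it. In
particular, $\lambda_k$ is the least weight of a described cut.

The set $K$ is never stored. Whenever Reingold's algorithm asks about an
edge, we recompute the answer from the description. Validity and the
label of any vertex can thus be computed within the claimed space. The
same holds for any bit of the weight of a described cut. Given two valid
descriptions, we can compare their weights, with either multiplied by
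$\alpha$. We can also test whether they define the same partition by
checking all vertex pairs. Each of these tasks composes a constant number
of the primitives of Section~\ref{sec:prelim}.

Enumerate all descriptions, keeping a valid one of least weight, and
output that weight. Then enumerate them again. Output the cut of each
valid description whose weight is at most $\alpha\lambda_k$, unless an
earlier valid description defines the same partition. At most three
descriptions are stored at any time, which proves the space bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (a), take $k=2$ and $\alpha=1$. Hardness already holds for $b=1$,
since undirected connectivity is $\mathsf L$-hard under $\mathsf{NC}^1$
reductions~\cite{CM87}.

For (b), the weight of a partition is the total weight of the hyperedges
meeting at least two blocks. Replace each hyperedge by a path through its
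vertices, and give each path edge the weight of the hyperedge. The weight
of any partition in this graph is between $1$ and $r-1$ times its weight
in the hypergraph. If the graph has a $k$-cut of weight zero, that cut is
optimal. Otherwise an optimal hypergraph $k$-cut appears in the list of
Theorem~\ref{thm:main} with $\alpha=r-1$. Evaluate each listed cut in the
hypergraph and keep the description of a lightest one.
\end{proof}

\begin{remark}[The space for listing is optimal]
On the unweighted $n$-cycle, $\lambda_k=k$. Suppose
$\alpha k\leq\sqrt n$. Any $\alpha k$ edges are the crossing edges of a
$k$-cut, obtained by labeling the remaining arcs cyclically. The list
then has at least $\binom n{\alpha k}\geq n^{\alpha k/2}$ entries. A
halting machine with space $s\geq\log N$ runs for $2^{O(s)}$ steps, so it
needs $s=\Omega(\alpha k\log n)$ to print them.
\end{remark}

\section{Proof of the weak skeleton theorem}\label{sec:skeleton}

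We use two further published results. First, for fixed $\gamma\geq1$, a
connected $n$-vertex graph has $O(n^{2\gamma})$ cuts of value at most
$\gamma$ times the minimum~\cite{KS96}. Second, the expander Chernoff
bound~\cite{Gil98,Hea08} and \eqref{eq:expander} give, for every
$f:\Omega\to[0,1]$ and $\delta>0$,
\begin{equation}\label{eq:chernoff}
 \Pr\Bigl[\frac1t\sum_{i=1}^tf(s_i)<\E f-\delta\Bigr]
 \leq2\exp(-\delta^2t/8).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Use the scale $W=\Lambda/\varepsilon$ and the least prime
$Q\geq n^2/\varepsilon^2$. Let $t=C\lceil\log_2n\rceil$, where $C$ is a
sufficiently large multiple of $1/\varepsilon$ depending only on
$\varepsilon$. Take two independent random walks, with $t$ and
$t'=\varepsilon t$ seeds. Let $F$ and $J$ be the multigraphs formed by
their layers, with one copy of an edge for each layer containing it. Put
\[
 H=F+J,\qquad \kappa=(1-2\varepsilon)\,\varepsilon t .
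\]
We first assume that the starting seeds are exactly uniform.

\emph{The upper bound.}
A cut has at most $n^2/2$ edges, and $c_G(S)\geq\Lambda$. By
\eqref{eq:marginals}, the expected number of edges of one layer leaving
$S$ is at most
\[
 \frac{\varepsilon c_G(S)}{\Lambda}+\frac{\varepsilon^2}{2}
 \leq\Bigl(1+\frac\varepsilon2\Bigr)\frac{\varepsilon c_G(S)}{\Lambda}.
\]
There are $(1+\varepsilon)t$ layers. Since $\varepsilon\leq1/10$,
\begin{equation}\label{eq:upper}
 \E\,c_H(S)\leq
 \frac{(1+\varepsilon)(1+\varepsilon/2)}{1-2\varepsilon}\,
 \kappa\,\frac{c_G(S)}\Lambda
 \leq(1+5\varepsilon)\,\kappa\,\frac{c_G(S)}\Lambda .
\end{equation}

\emph{The protection graph.}
A partition of $V$ into $j\geq2$ blocks has weight at least $j\Lambda/2$,
so $V$ is $(\Lambda/2)$-strong. Apply Theorem~\ref{thm:sampling} to the
layers of $J$, with $D=\varnothing$ and $\cP=\{V\}$. Any fixed set of at
least $t'/2$ steps gives a disconnected union with probability at most
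\[
 n\exp\bigl(-\varepsilon(t'/2-1)/64\bigr)\leq2n\exp(-\varepsilon t'/128).
\]
Choose $\rho\in(0,1/2)$, depending only on $\varepsilon$, with
$-\rho\ln\rho-(1-\rho)\ln(1-\rho)\leq\varepsilon/256$. There are at most
$\exp(\varepsilon t'/256)$ ways to omit at most $\rho t'$ steps. Except
with probability $2n\exp(-\varepsilon t'/256)$, every such omission leaves
a connected union. Every cut is then crossed by more than $\rho t'$
layers, so $\lambda(J)\geq\rho\varepsilon t$.

\emph{The unprotected cuts.}
Fix such a $J$. A cut with $c_J(S)\geq\kappa$ already has
$c_H(S)\geq\kappa$. Every other cut has
$c_J(S)<\varepsilon t\leq\lambda(J)/\rho$, so there are $O(n^{2/\rho})$
of them. This family is independent of $F$.

Fix one of these cuts. Let $Z$ be the number of its edges in a uniform
layer, and put $m=\E Z$. By \eqref{eq:marginals}, $m\geq\varepsilon$.
Pairwise independence gives $\E Z^2\leq m+m^2$, so by Cauchy--Schwarz
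\[
 \Pr[Z>0]\geq\frac{m^2}{m+m^2}\geq\frac{\varepsilon}{1+\varepsilon}
 \geq\varepsilon-\varepsilon^2 .
\]
Apply \eqref{eq:chernoff} to the indicator of $Z>0$ with
$\delta=\varepsilon^2$. At least $(\varepsilon-2\varepsilon^2)t=\kappa$
layers of $F$ cross the cut, except with probability
$2\exp(-\varepsilon^4t/8)$. Altogether,
\[
 \Pr[\lambda(H)<\kappa]\leq
 2n\exp(-\varepsilon^2t/256)+O(n^{2/\rho})\exp(-\varepsilon^4t/8).
\]
Since $\rho$ does not depend on $C$, this is at most $\varepsilon/(2n)$
for large $C$.

\emph{Random bits and space.}
The expander's degree is a power of two, so each step uses a constant
number of bits. Generate the pair of starting seeds by reducing a uniform
integer of $O_\varepsilon(\log n)$ bits modulo $Q^4$. With enough bits,
no pair has more than $1+\varepsilon/2$ times its uniform probability.
Probabilities and nonnegative expectations grow by at most this factor.
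As $(1+5\varepsilon)(1+\varepsilon/2)\leq1+6\varepsilon$, both stated
bounds follow. The multiplicity of an edge in $H$ is found by counting
the layers containing it, in space $O_\varepsilon(\log N)$.

\emph{A fixed minimum cut.}
Let $\Lambda=\lambda(G)$, let $S^*$ be a minimum-cut shore, and put
$Y=c_H(S^*)/\kappa$. On the event $\mathcal E$ that
$\lambda(H)\geq\kappa$, we have $Y\geq1$. Moreover,
\[
 \E[(Y-1)\mathbf 1_{\mathcal E}]\leq(1+6\varepsilon)-(1-\varepsilon)
 =7\varepsilon .
\]
By Markov's inequality, $\mathcal E$ and $Y\leq1+28\varepsilon$ hold
together with probability at least $1-\varepsilon-1/4>1/2$.
\end{proof}

\section*{Statement on AI use}

This paper, including its proofs, was written by an AI system. The proofs
have not been checked in a proof assistant.

\end{document}
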